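\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\boldhead}[1]{\par\bigskip\noindent\textbf{#1}\par\nobreak\noindent\ignorespaces}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\dist}{dist}

\title{Homomorphisms from dense subgroups of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
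\maketitle

\begin{abstract}
Let $\Gamma$ be any dense subgroup of the identity component of the homeomorphism or diffeomorphism group of a closed connected manifold $M$. Assume only that some nontrivial element of $\Gamma$ fixes an open set pointwise. We prove that every faithful $C^1$ action of $\Gamma$ on a compact connected manifold $N$ has a continuous equivariant map to the space of nonempty subsets of $M$ with at most $\dim N/\dim M$ points. In particular $\dim N\geq\dim M$, and if equality holds the action is semiconjugate to a lift to a finite cover of $M$.

The main ingredient is a theorem on Thompson's group $F$ that holds in every dimension: when a product of copies of $[F,F]$ acts by $C^1$ diffeomorphisms on a compact $d$-manifold, each point is moved by at most $d$ of the factors. It follows, for instance, that $F$ has no faithful volume-preserving $C^1$ action on any compact manifold.
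\end{abstract}

\section{Introduction}

Throughout, $M$ is a connected smooth manifold without boundary, of dimension $n\geq1$, and $N$ is a compact smooth manifold of dimension $d\geq 1$, possibly with boundary. We ask in what ways a group $\Gamma$ of transformations of $M$ can act on $N$. When $M$ is closed and $\Gamma$ is smooth, there are some familiar constructions.

\begin{example}\label{easy}\hspace{1pt}
\begin{enumerate}[a)]
\item The action may lift to a finite cover of $M$.
\item $\Gamma$ acts on bundles over $M$, such as the projectivized tangent bundle.
\item $\Gamma$ acts diagonally on $M^k$.
\end{enumerate}
In each case a point of $N$ determines at most $d/n$ points of $M$, continuously and equivariantly.
\end{example}

Filipkiewicz \cite{Fi} showed that isomorphisms between full diffeomorphism groups come from diffeomorphisms of the underlying manifolds. The study of homomorphisms started with the following question.

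\begin{question}[Ghys \cite{Gh}]\label{ghq}
For closed $M$ and $N$, does an embedding of $\Diff^\infty(M)_0$ in $\Diff^\infty(N)_0$ force $\dim M\leq\dim N$?
\end{question}

Mann \cite{Ma} settled the case $\dim N=1$ and classified the homomorphisms there. Hurtado \cite{Hur} answered the question in general. Chen and Mann \cite{CM} then showed that the orbits of actions of $\Homeo(M)_0$, and of continuous actions of $\Diff^r(M)_0$, lie over configuration spaces of $M$.

The last two results need the whole group. They pass through continuity of the homomorphism, which is proved by forming infinite products chosen after the homomorphism is given. This cannot be done in a countable group. Whether small subgroups already remember the manifold has been asked in several forms; see \cite{KK, MW}. In dimension one there is a general answer. Brum, Matte Bon, Rivas and Triestino \cite{BMRT} prove that a $C^1$ action on $\R$, without global fixed points, of a locally moving group of homeomorphisms of $\R$ is semiconjugate to the given action or to a non-faithful one. In higher dimensions, rigidity has come mainly from higher rank lattices \cite{BFH}, which act only on special manifolds; see the discussion in \cite{EN}.

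\boldhead{Our results}
We show that the pattern of Example \ref{easy} holds for every dense subgroup whose action on $M$ is not topologically free, in all dimensions $n$ and $d$.

\begin{theorem}\label{dense}
Let $M$ be closed, and let $\Gamma\subset\Homeo(M)$ be a group whose $C^0$ closure contains $\Diff^\infty(M)_0$. Suppose that some nontrivial element of $\Gamma$ is the identity on a nonempty open set. Let $\Gamma$ act faithfully by $C^1$ diffeomorphisms on a compact connected manifold $N$.
\begin{enumerate}[a)]
\item There is a continuous equivariant map from $N$ to the space of nonempty subsets of $M$ with at most $d/n$ points. In particular $d\geq n$.
\item If $d<2n$, this map is a surjection $\pi\colon N\to M$, and for every field $\Bbbk$ the sheaves $R^q\pi_*\Bbbk$ are locally constant of finite rank.
\item If $d=n$, the action of $\Gamma$ on $M$ lifts to a finite cover $M'$, and $\pi$ lifts to an equivariant map $N\to M'$ whose fibers are connected and \v{C}ech acyclic over every field. This map is an isomorphism on integral homology.
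\end{enumerate}
\end{theorem}

Subsets of $M$ carry the Hausdorff topology. The group $\Gamma$ may be countable, and its elements need not be smooth. For example, one may take any dense subgroup of $\Diff^r(M)_0$ and adjoin any one nontrivial diffeomorphism supported in a ball. Thompson's group $T$, acting on the circle, is another example.

Theorem \ref{dense} follows from a local statement, in which $M$ need not be compact. A \emph{ball} is the image of a round open ball under a smooth embedding $\R^n\to M$. For an open set $W\subset M$, let $\Gamma_W$ be the group of elements of $\Gamma$ with compact support in $W$. Let $D(W)$ be the group of $C^\infty$ diffeomorphisms isotopic to the identity with compact support in $W$.

\begin{definition}
A group $\Gamma\subset\Homeo(M)$ is \emph{locally approximating} if, for every ball $B$, the $C^0$ closure of $\Gamma_B$ contains $D(B)$. We write $K_W$ for the group generated by the commutator subgroups $[\Gamma_B,\Gamma_B]$, as $B$ ranges over the balls in $W$.
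\end{definition}

The term is borrowed from \cite{KN}, where homeomorphisms are approximated. We say that a group \emph{moves} a point if it does not fix it.

\begin{theorem}\label{main}
Let a locally approximating group $\Gamma\subset\Homeo(M)$ act on $N$ by $C^1$ diffeomorphisms. Then each $y\in N$ determines a finite, possibly empty, set $\Sigma(y)\subset M$ with the following properties.
\begin{enumerate}[a)]
\item For $W\subset M$ open, $K_W$ moves $y$ if and only if $W$ meets $\Sigma(y)$.
\item $\Sigma(\gamma y)=\gamma\Sigma(y)$ for all $\gamma\in\Gamma$.
\item $\Sigma$ is continuous: the set $\{y:\Sigma(y)\cap A\neq\emptyset\}$ is open if $A$ is open, and closed if $A$ is compact.
\item $|\Sigma(y)|\leq d/n$.
\end{enumerate}
In particular, if the action is faithful then $d\geq n$.
\end{theorem}

The $C^1$ hypothesis is sharp. For bi-Lipschitz actions even the inequality $d\geq n$ fails; see Section \ref{remarks}.

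\boldhead{From algebra to topology}
Mann's proof rests on the fact that, on a 1-manifold, large commuting groups of $C^2$ diffeomorphisms cannot move the same point. She points out that this fails on the plane, and asks for a substitute in higher dimensions \cite[Section 6]{Ma}. Here is ours. Let $F'$ denote the commutator subgroup of Thompson's group $F$.

\begin{theorem}\label{product}
Let $(F')^m$ act by $C^1$ diffeomorphisms on a compact $d$-manifold. Then every point is moved by at most $d$ of the $m$ factors.
\end{theorem}

The bound is attained on the $d$-torus, because $F'$ acts smoothly and faithfully on the circle \cite{GS}. A locally approximating group contains a copy of $F'$ in every ball, so Theorem \ref{product} says that a point of $N$ feels at most $d$ disjoint balls of $M$.

We give two further applications.

\begin{corollary}\label{volume}
No locally approximating group has a faithful $C^1$ action on a compact manifold preserving a probability measure of full support. Every $C^1$ action of $F$ that preserves such a measure factors through the abelianization $\Z^2$.
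\end{corollary}

\begin{corollary}\label{extension}
Let $M$ and $\Gamma$ be as in Theorem \ref{dense}, with $n\geq2$. The action of $\Gamma$ on $M$ does not extend to a $C^1$ action on any compact manifold with boundary $M$.
\end{corollary}

Corollary \ref{extension} concerns the extension problem of Ghys \cite{Gh}. Compare \cite{CM} for continuous actions of the full diffeomorphism group, and \cite{MN} for subgroups.

\boldhead{Outline}
Section \ref{comm} proves Theorem \ref{product}, using Lyapunov exponents and a pigeonhole argument. Section \ref{cont} constructs $\Sigma$ and shows that it is continuous. A continuous map can raise dimension, so the bound $d/n$ needs a separate, cohomological argument, which is given in Section \ref{mainpf}. Section \ref{appl} deduces Theorem \ref{dense} and the corollaries. Section \ref{remarks} discusses the hypotheses.

\section{Commuting copies of Thompson's group}\label{comm}

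We realize $F'$ as the group of compactly supported piecewise linear homeomorphisms of $\R$ with finitely many breakpoints, all dyadic, and with slopes that are powers of $2$. For a compact interval $I$ with dyadic endpoints, let $P_I\subset F'$ be the subgroup supported in $I$. Our convention is $[a,b]=aba^{-1}b^{-1}$.

\begin{fact}[see {\cite[\S\S 3--4]{CFP}}]\label{facts}\hspace{1pt}
\begin{enumerate}[a)]
\item $P_I$ is isomorphic to $F=\langle a,b\mid[ab^{-1},a^{-1}ba],\,[ab^{-1},a^{-2}ba^2]\rangle$. Every proper quotient of $F$ is abelian.
\item $[P_I,P_I]$ consists of the elements with support in the interior of $I$. It is simple and isomorphic to $F'$.
\item $P_I$ is transitive on increasing $j$-tuples of dyadic points interior to $I$, for every $j$.
\end{enumerate}
\end{fact}

If $I$ and $J$ overlap in a nondegenerate interval, then $P_I$ and $P_J$ generate $P_{I\cup J}$. Indeed, fix a dyadic point $x$ interior to $I\cap J$. By c), any element of $P_{I\cup J}$ can be multiplied by an element of $P_I$ or $P_J$ so as to fix $x$, and it then splits into its parts on the two sides of $x$.

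\begin{lemma}\label{linear}
Let $G$ be a simple group containing arbitrarily large families of pairwise commuting nonabelian subgroups. Then every finite dimensional representation of $G$, over any field, is trivial.
\end{lemma}

\begin{proof}
A nontrivial representation, say of dimension $r$, is faithful. Let $A_1,\dots,A_l$ be pairwise commuting nonabelian subgroups. The matrices commuting with $A_1,\dots,A_j$ form a vector space that contains $A_{j+1}$ but not $A_j$. These spaces decrease strictly, so $l\leq r^2$.
\end{proof}

Fix a Riemannian metric on $N$. For a finite set $S$ of diffeomorphisms of $N$, put
\[ \delta_S(y)=\max_{s\in S}\dist(sy,y). \]
Since $C^1$ diffeomorphisms of $N$ are bi-Lipschitz, each $g\in\langle S\rangle$ satisfies $\dist(gy,y)\leq C_g\,\delta_S(y)$ for all $y$. The next lemma adapts the proof of Thurston's stability theorem \cite{Th2}.

\begin{lemma}\label{thurston}
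Let $F'$ act on $N$ by $C^1$ diffeomorphisms. Let $I$ lie in the interior of $I'$, and let $S$, $S'$ be finite generating sets of $P_I$, $P_{I'}$. For every $\eta>0$ there is $c>0$ such that $\delta_{S'}(y)<c$ implies $\delta_S(y)\leq\eta\,\delta_{S'}(y)$.
\end{lemma}

\begin{proof}
Otherwise there are points $y_j\to y$ with $\epsilon_j:=\delta_{S'}(y_j)\to0$ and $\delta_S(y_j)>\eta\epsilon_j$. Note that $\epsilon_j>0$ and that $P_{I'}$ fixes $y$. Choose an interval $J$ with $I$ interior to $J$ and $J$ interior to $I'$. Then $P_J\subset[P_{I'},P_{I'}]$, so by Lemma \ref{linear} every element of $P_J$ has derivative the identity at $y$.

In a chart at $y$, set $v_j(p)=py_j-y_j$ for $p\in P_J$. This is $O(\epsilon_j)$ for each $p$. Applying the mean value inequality to $p-\mathrm{id}$ gives
\[ v_j(pq)=v_j(p)+v_j(q)+o(\epsilon_j). \]
Hence $v_j(p)=o(\epsilon_j)$ for every $p\in[P_J,P_J]$. This group contains $S$, a contradiction.
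\end{proof}

We also use the multiplicative ergodic theorem for $\Z^m$, in the following form.

\begin{theorem}[Oseledets; see \cite{Hu, BRHW}]\label{oseledets}
Let $\Z^m$ act ergodically on a probability space $(X,\mu)$, preserving $\mu$. Let $A(v,x)\in\mathrm{GL}_d(\R)$ be a measurable cocycle such that $A(v,\cdot)^{\pm1}$ is bounded for each $v\in\Z^m$. Then there are at most $d$ linear functionals $\chi$ on $\R^m$ such that, for each $v\in\Z^m$,
\[ \lim_{t\to\infty}\frac1t\int\log\max\big(\|A(tv,x)\|,\|A(tv,x)^{-1}\|\big)\,d\mu(x)=\max_\chi|\chi(v)|. \]
\end{theorem}

\boldhead{Proof of Theorem \ref{product}}
Suppose that $m>d$ and that some point is moved by all $m$ factors. We write $g^{(i)}$ for the element $g\in F'$ placed in the $i$th factor.

The plan is to apply random contractions of $\R$ in each factor. Lemma \ref{thurston} keeps the resulting walk away from the fixed sets of the factors, in the manner of a Margulis function \cite{EM}. Since $m>d$, some direction in $\R^m$ lies in the kernel of all Lyapunov functionals; this is a familiar step in the Zimmer program \cite{BFH}. In that direction we find exponentially many commuting conjugates of a fixed subgroup with very little growth of derivatives, and two of them must nearly coincide.

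\medskip\noindent\textit{Step 1: a compact set that the walk cannot leave.}
Let $P_0=P_{[0,1]}$, $P_1=P_{[-1,2]}$ and $P_2=P_{[-2,3]}$. Fix finite generating sets $S_0$ of $P_0$ and $S_2$ of $P_2$. Since $P_0\subset[P_1,P_1]$, there is a finite set $S_1\subset P_1$, containing the identity, with
\begin{equation}\label{S1}
P_0\subset\langle\, p^{-1}q^{-1}pq : p,q\in S_1\rangle.
\end{equation}
Let $E=\{pq:p,q\in S_1\}$. Choose $a_0,a_1\in F'$ that map $[-2,3]$ onto disjoint subintervals of $[0,1]$. A \emph{letter} is a pair $\ell=(\iota,e)$ in $\cL=\{0,1\}\times E$. We call $\iota$ its \emph{bit}, and we let $\ell$ stand for the group element $a_\iota e$. Every letter satisfies
\begin{equation}\label{contract}
\ell P_2\ell^{-1}\subset P_0.
\end{equation}

Let $u(y)=\min_i\delta_{S_0^{(i)}}(y)$, and let $O=\{u>0\}$ be the set of points moved by every $P_0^{(i)}$. This set is nonempty. Indeed, if $y$ is moved by all factors, then by simplicity of $F'$ there are $g_i\in F'$ such that $(g_i^{-1}P_0g_i)^{(i)}$ moves $y$, and then $(g_1,\dots,g_m)y\in O$. By \eqref{contract}, each $\ell^{(i)}$ maps $O$ into itself.

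Now let $\boldsymbol\ell\in\cL^m$, viewed as an element of $(F')^m$. By \eqref{contract} there is a constant $C$ with
\[ \delta_{S_2^{(i)}}(y)\leq C\,\delta_{S_0^{(i)}}(\boldsymbol\ell y)\qquad\text{for all } y,\ i,\ \boldsymbol\ell. \]
Applying Lemma \ref{thurston} to each factor with $\eta=1/(2C)$, we find $c>0$ such that
\[ u(\boldsymbol\ell y)\geq\min(2u(y),c)\qquad\text{for all } y,\ \boldsymbol\ell. \]
So $Z=\{u\geq c\}$ is a nonempty compact set that $\cL^m$ maps into itself. Moreover, any compact subset of $O$ is mapped into $Z$ by all sufficiently long products of elements of $\cL^m$.

\medskip\noindent\textit{Step 2: an ergodic $\Z^m$-action.}
For a probability measure $\nu$ on $N$, let $\Pi_i\nu$ be the average of $\ell^{(i)}_*\nu$ over $\ell\in\cL$. These operators commute. Put $\Pi=\Pi_1\cdots\Pi_m$, and let $\mathcal P$ be the nonempty compact convex set of $\Pi$-invariant probability measures on $Z$. If $\nu\in\mathcal P$, then $\Pi_i\nu$ is $\Pi$-invariant and is supported on a compact subset of $O$. By Step 1 it is therefore supported on $Z$. So each $\Pi_i$ preserves $\mathcal P$, and by the Markov--Kakutani theorem the $\Pi_i$ have common fixed points in $\mathcal P$. Let $\nu$ be an extreme point of the set of common fixed points.

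Let $\Omega_+$ be the space of $m$-tuples of sequences of letters $\omega^i=(\omega^i_s)_{s\geq0}$, with the uniform product measure $\beta$. Define
\[ T_i(\omega,y)=\big(\sigma_i\omega,\ (\omega^i_0)^{(i)}y\big), \]
where $\sigma_i$ shifts the $i$th sequence. These maps commute and preserve $\beta\times\nu$.

They are jointly ergodic, by the following standard argument. Let $\phi$ be the indicator function of an invariant set, and let $\bar\phi(y)=\int\phi(\omega,y)\,d\beta(\omega)$. The conditional expectation of $\phi$ given $y$ and the letters at times less than $s$ is $\bar\phi\circ(T_1\cdots T_m)^s$. It converges to $\phi$ in $L^2$, and its norm does not depend on $s$. Hence $\phi=\bar\phi$, and the invariant set has the form $\Omega_+\times N_0$. The restrictions of $\nu$ to $N_0$ and to its complement are then invariant under every $\Pi_i$, so $\nu(N_0)\in\{0,1\}$.

Pass to the natural extension. This is the $\Z^m$-action $v\mapsto T^v$ on $\Omega\times N$ given by the same formulas, where $\Omega=(\cL^{\Z})^m$, with an ergodic invariant measure $\mu$ that projects to $\beta\times\nu$. It has the following property:
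\begin{quote}
$(*)$\quad the letters $\omega^i_s$ with $s\geq0$ are uniform and independent, and together they are independent of $y$ and of the letters at negative times.
\end{quote}
Indeed, $y$ and the letters at times in $[-s,0)$ are determined by the $N$-coordinate of $T^{-(s,\dots,s)}(\omega,y)$ and its letters at times in $[0,s)$.

\medskip\noindent\textit{Step 3: a direction of slow growth.}
Let $g(v,\omega)\in(F')^m$ be the element that $T^v$ applies to $y$. If $v_i>0$, its $i$th coordinate is $\omega^i_{v_i-1}\cdots\omega^i_0$. Its other coordinates do not depend on $\omega^i$. Let $A(v,\omega,y)$ be the derivative of $g(v,\omega)$ at $y$, read in a measurable orthonormal frame, and put
\[ \psi_v=\log 2+\log\max\big(\|A(v,\cdot)\|,\|A(v,\cdot)^{-1}\|\big)>0,\qquad \epsilon=\frac1{10\,d\,|E|^2}. \]
As $m>d$, the functionals of Theorem \ref{oseledets} vanish on a common line. They are bounded on the lattice points within bounded distance of that line, and some coordinate $v_i$ takes arbitrarily large positive values on these points. Choosing such a point far out, and then a large multiple of it, we obtain $v\in\Z^m$ and an index $i$ with
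\begin{equation}\label{slow}
\kappa:=v_i>0,\qquad\int\psi_v\,d\mu\leq\epsilon\kappa.
\end{equation}
Fix $v$ and $i$. From now on, elements of $P_1$ act through the $i$th factor.

There are only finitely many maps $g(v,\omega)$, and they are $C^1$. So there is $r>0$ such that, for all $(\omega,y)$, the map $g(v,\omega)$ is $\exp\psi_v(\omega,y)$-Lipschitz on the $r$-ball about $y$, and so is its inverse on the $r$-ball about $g(v,\omega)y$. For an integer $t\geq1$ put
\[ \Psi_t=\sum_{j=0}^{t-1}\psi_v\circ T^{jv},\qquad L=\exp(2|E|\epsilon\kappa t). \]
Composing these estimates gives:
\begin{quote}
$(**)$\quad if $\Psi_t(\omega,y)\leq\log L$, then $g(tv,\omega)$ is $L$-Lipschitz on the ball of radius $r/L$ about $y$, and its inverse is $L$-Lipschitz on the ball of radius $r/L$ about $g(tv,\omega)y$.
\end{quote}

\medskip\noindent\textit{Step 4: pigeonhole.}
Below, $C$ denotes constants independent of $t$. For $e\in E$, let $\omega[e]$ be obtained from $\omega$ by replacing the $E$-component of the letter $\omega^i_0$ with $e$. By $(*)$ and \eqref{slow},
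\[ \int\sum_{e\in E}\Psi_t(\omega[e],y)\,d\mu=|E|\int\Psi_t\,d\mu\leq\tfrac12\log L. \]
Let $\iota\in\{0,1\}^{\kappa t}$ list the bits of $\omega^i_0,\dots,\omega^i_{\kappa t-1}$. By $(*)$ and Fubini's theorem, we can fix a point $y=y_t\in Z$, and all of $\omega$ except $\iota$, so that the average of the integrand over $\iota$ is at most $\frac12\log L$. Then at least half of the values of $\iota$ are \emph{good}, meaning that $\Psi_t(\omega[e],y)\leq\log L$ for all $e\in E$. Put $w_\iota=g(tv,\omega[1])$, so that
\[ g(tv,\omega[e])=w_\iota e. \]

The points $(w_\iota ey)_{e\in E}$ lie in the compact manifold $N^E$, of dimension $d|E|$. There are at least $2^{\kappa t-1}$ good values of $\iota$. So for large $t$, two distinct good values give elements $w$ and $w'$ with
\begin{equation}\label{close}
\dist(wey,w'ey)\leq\Delta:=C\,2^{-\kappa t/(d|E|)}\qquad\text{for all }e\in E.
\end{equation}
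Since $6/10<\log2$, our choice of $\epsilon$ gives $L^3\Delta\to0$ as $t\to\infty$.

Let $h=w^{-1}w'$, which lies in the $i$th factor. We claim that $hP_1h^{-1}$ commutes with $P_1$. The $i$th coordinates of $w$ and $w'$ are products of letters with the same $E$-components. Elements of $E$ preserve $[-1,2]$, while $a_0$ and $a_1$ map $[-1,2]$ to disjoint subintervals of itself. Looking at the leftmost position where the bits differ, we see that $w$ and $w'$ map $[-1,2]$ to disjoint intervals. This proves the claim.

On the other hand, $h$ nearly fixes each point $ey$. By $(**)$, the maps $w$ and $w'$ are $CL$-Lipschitz on the ball of radius $1/(CL)$ about $ey$, and their inverses are $CL$-Lipschitz on the balls of radius $r/L$ about $wey$ and $w'ey$ respectively. Together with \eqref{close}, this shows that for large $t$, all $e\in E$, and all $z$ with $\dist(z,ey)\leq1/(CL^2)$,
\begin{equation}\label{almost}
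\dist(h^{\pm1}z,\,ey)\leq C\big(L^2\dist(z,ey)+L\Delta\big).
\end{equation}
Let $p,q\in S_1$. Apply \eqref{almost} with $e=1$ and then with $e=q$; the second application is allowed because $L^3\Delta\to0$. We get
\[ \dist(p\,hqh^{-1}y,\ pqy)\leq CL^3\Delta. \]
Using $e=p$ and then $e=qp$, we get in the same way
\[ \dist(hqh^{-1}p\,y,\ qpy)\leq CL^3\Delta. \]
But $p$ commutes with $hqh^{-1}$. Hence $\dist(pqy_t,qpy_t)\to0$ for all $p,q\in S_1$. By \eqref{S1}, any limit point of $(y_t)$ is fixed by $P_0^{(i)}$. Such a point lies in $Z\subset O$, a contradiction. \qed

\section{Supports and continuity}\label{cont}

In this section and the next, $\Gamma\subset\Homeo(M)$ is locally approximating and acts on $N$ by $C^1$ diffeomorphisms. We use two classical properties of the groups $D(W)$.

\begin{theorem}[Thurston \cite{Th1}; see {\cite[Chapter 2]{Ba}}]\label{simple}
If $W$ is connected, $D(W)$ is simple. If $W$ is the union of open sets $W_j$, then $D(W)$ is generated by the groups $D(W_j)$.
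\end{theorem}

For a ball $B$ we have $K_B=[\Gamma_B,\Gamma_B]$, and the closure of this group contains $[D(B),D(B)]=D(B)$. It follows that
\begin{equation}\label{approx}
\text{the closure of $K_W$ contains $D(W)$, for every open set $W$.}
\end{equation}
We will twice use the following well-known identity. If $g(V)\cap V=\emptyset$ and $f,f'$ are supported in $V$, then
\begin{equation}\label{double}
[[f,g],f']=[f,f'].
\end{equation}

\begin{lemma}\label{KB}
Let $B$ be a ball.
\begin{enumerate}[a)]
\item $K_B$ is simple and has no nontrivial finite dimensional representation.
\item If $B$ is a union of balls $V_j$, the groups $K_{V_j}$ generate $K_B$.
\item $K_B$ contains a copy of $F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $a,b\in\Gamma_B$ have supports in a compact set $A\subset B$. By \eqref{approx} there are $s,s'\in K_B$ with $A$, $sA$, $s'A$ pairwise disjoint. Then $[a,b]=[[a,s],[b,s']]$, so $K_B$ is perfect. A nontrivial normal subgroup of $K_B$ has an element that displaces some ball $V\subset B$. By \eqref{double} it contains $[K_V,K_V]=K_V$. Some element of $K_B$ maps $A$ into $V$, so the subgroup contains $[a,b]$, and hence it is all of $K_B$. Finally, Lemma \ref{linear} applies, using disjoint balls in $B$.

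b) Let $G$ be the group generated by the $K_{V_j}$. By Theorem \ref{simple} its closure contains $D(B)$. So for $a,b,A$ as above, some element of $G$ maps $A$ into one of the $V_j$. Thus $[a,b]\in G$.

c) We follow the one-dimensional construction in \cite{KKL}. Identify $B$ with $\R^n$, and let $A_t=\{|x|\geq t\}$. By approximating radial diffeomorphisms, we find $f\in K_{\{1<|x|<3\}}$ and $g\in K_{\{2<|x|<4\}}$ with
\[ f(A_2)\subset A_{5/2},\qquad g(A_{5/2})\subset A_3. \]
For $j\geq1$, the element $(gf)^jg(gf)^{-j}$ is supported in $A_3$, so it commutes with $f$. Thus $a=(gf)^{-1}$ and $b=g^{-1}$ satisfy the relations of $F$. They do not commute, because $g$ is not supported in $A_3$. By Fact \ref{facts} they generate a copy of $F$.
\end{proof}

\begin{definition}
For $y\in N$, let $\Sigma(y)$ be the set of $x\in M$ such that $K_B$ moves $y$ for every ball $B$ containing $x$.
\end{definition}

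Maps of this kind, built from subgroups with small support, appear in \cite{CM} and, for groups acting on Cantor sets, in \cite{MB}.

\begin{proposition}\label{sigma}
Parts a) and b) of Theorem \ref{main} hold, and $|\Sigma(y)|\leq d$ for all $y$. For $W$ open, the set $\{y:\Sigma(y)\cap W\neq\emptyset\}$ is open.
\end{proposition}

\begin{proof}
If $W$ meets $\Sigma(y)$, then $K_W$ moves $y$ by definition. If it does not, each ball in $W$ is a union of balls $V$ with $K_V$ fixing $y$, so $K_W$ fixes $y$ by Lemma \ref{KB} b). This proves a), and the openness statement follows. Part b) holds because $\gamma K_V\gamma^{-1}\subset K_B$ whenever $V$ and $B$ are balls with $\gamma V\subset B$.

Suppose that $d+1$ disjoint balls $B_i$ meet $\Sigma(y)$. Each $K_{B_i}$ is simple, so it is generated by its subgroups isomorphic to $F'$, and one of these moves $y$. Subgroups supported in different balls commute. This contradicts Theorem \ref{product}.
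\end{proof}

The other half of continuity says that points of $\Sigma$ do not disappear in a limit. This uses differentiability again: it fails at the poles for the action of $\Homeo(S^n)$ on the suspension $S^{n+1}$.

\begin{proposition}\label{closed}
If $y_j\to y$, $x_j\in\Sigma(y_j)$ and $x_j\to x\in M$, then $x\in\Sigma(y)$.
\end{proposition}

\begin{proof}
We first treat the case $\Gamma=F'$, $M=\R$. By Fact \ref{facts}, this group is locally approximating, and $K_I=\Gamma_I$ for every open interval $I$.

Suppose that $x\notin\Sigma(y)$. Since $|\Sigma(y_j)|\leq d$, we may pass to a subsequence along which $\Sigma(y_j)$ converges to a finite subset of $[-\infty,\infty]$. Choose an open interval $I\ni x$ that misses $\Sigma(y)$ and whose closure contains no point of this limit set other than $x$. Choose dyadic points
\[ a<b<c<x<c'<b'<a' \]
in $I$ (here $x$ itself need not be dyadic). Let $S$ be a finite generating set of $P_{[b,b']}$. Adding generators of $P_{[a,c]}$ and $P_{[c',a']}$, we get a finite generating set $S'$ of $P_{[a,a']}$. For large $j$ the added generators fix $y_j$, by Proposition \ref{sigma}. Hence $\delta_{S'}(y_j)=\delta_S(y_j)$. This tends to $0$, because $K_I$ fixes $y$. Lemma \ref{thurston} with $\eta=1/2$ now gives $\delta_S(y_j)=0$ for large $j$. But $P_{[b,b']}$ moves $y_j$, since $x_j\in(b,b')$. This is a contradiction.

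Now let $\Gamma$ be general, and let $B$ be a ball containing $x$. Take a copy $G\subset K_B$ of $F'$ and a nontrivial element $g\in G$. Since $g^{d!}\neq1$, the set of $z\in B$ for which $z,gz,\dots,g^dz$ are distinct is nonempty and open. After conjugating $G$ by an element of $K_B$, we may assume that this set contains $x$, and hence $x_j$ for large $j$. Then $g$ cannot preserve the set $\Sigma(y_j)$, which has at most $d$ points. So $g$ moves $y_j$.

Let $\Sigma_G$ be the map from $N$ to finite subsets of $\R$ associated with the action of $G\cong F'$. As a homeomorphism of $\R$, the element $g$ has support in a bounded open interval $I$. By Proposition \ref{sigma}, $\Sigma_G(y_j)$ meets $I$. By the first case, $\Sigma_G(y)$ meets the closure of $I$. Thus $G$ moves $y$, and so does $K_B$. Since $B$ was arbitrary, $x\in\Sigma(y)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainpf}

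Propositions \ref{sigma} and \ref{closed} give parts a), b) and c). It remains to improve the bound on $|\Sigma(y)|$ from $d$ to $d/n$. We show that, on its top stratum, $\Sigma$ behaves cohomologically like an approximate fibration in the sense of \cite{CD}.

Let $k=\max_y|\Sigma(y)|$, and assume $k\geq1$. Choose a point where the maximum is attained, and disjoint balls $U_1,\dots,U_k$ about the corresponding points of $M$. Put
\[ Q=U_1\times\dots\times U_k,\qquad N_Q=\{y:\Sigma(y)\text{ meets every }U_i\}. \]
Then $N_Q$ is nonempty and open. For $y\in N_Q$, the set $\Sigma(y)$ consists of exactly one point in each $U_i$. This defines a map
\[ \pi\colon N_Q\to Q. \]
By part c) and compactness of $N$, the map $\pi$ is continuous and proper. It is equivariant for $K_{U_1}\times\dots\times K_{U_k}$. All orbits of this group in $Q$ are dense by \eqref{approx}, and the image of $\pi$ is closed, so $\pi$ is surjective.

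Identify each $U_i$ with $\R^n$. Let $U_i(r)$ be the open ball of radius $r$ about the origin, let $Q_r=\prod_iU_i(r)$, and let $N_r=\pi^{-1}(Q_r)$. Cohomology has coefficients in a fixed field $\Bbbk$. Recall that $R^q\pi_*\Bbbk$ is the sheaf associated with the presheaf $V\mapsto H^q(\pi^{-1}V)$.

\begin{proposition}\label{constant}
Let $A^q$ be the image of the restriction map $H^q(N_3)\to H^q(N_1)$. Then $A^q$ is finite dimensional, and over $Q_1$ the sheaf $R^q\pi_*\Bbbk$ is constant with stalk $A^q$.
\end{proposition}

\begin{proof}
Since $\pi$ is proper, $N_2$ has compact closure in the manifold $N_3$, so a finite polyhedron lies between them. Thus the image of $H^q(N_3)\to H^q(N_2)$ is finite dimensional, and so is $A^q$. The group $G=\prod_iK_{U_i(2)}$ preserves $N_2$ and $N_3$, so it acts linearly on this image. By Lemma \ref{KB} a), the action is trivial:
\begin{equation}\label{trivial}
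(\gamma^*\alpha)|_{N_2}=\alpha|_{N_2}\qquad\text{for all }\gamma\in G,\ \alpha\in H^q(N_3).
\end{equation}
Restriction defines a map from the constant sheaf $A^q$ on $Q_1$ to $R^q\pi_*\Bbbk$. We check that it is bijective on the stalk at each $x=(x_1,\dots,x_k)\in Q_1$.

\medskip\noindent\textit{Injectivity.}
Suppose that $\alpha\in H^q(N_3)$ vanishes on $\pi^{-1}(V)$ for some neighborhood $V\subset Q_1$ of $x$. By \eqref{approx} there is $\gamma\in G$ with $\gamma(Q_1)\subset V$. Then $\gamma^*\alpha$ vanishes on $N_1$. By \eqref{trivial}, so does $\alpha$.

\medskip\noindent\textit{Surjectivity.}
Let $\alpha\in H^q(\pi^{-1}V)$, where $V=\prod_iV_i$ is an open neighborhood of $x$. Choose closed round balls $C_i\subset V_i$ centered at $x_i$. A radial diffeomorphism in $D(U_i\setminus C_i)$ maps the closure of $U_i(3)$ into $V_i$. By \eqref{approx}, so does some $\gamma_i\in K_{U_i\setminus C_i}$. The product $\gamma=\gamma_1\cdots\gamma_k$ maps $N_3$ into $\pi^{-1}(V)$. By Theorem \ref{main} a), it is the identity on $\pi^{-1}(\prod_iC_i)$. So $\gamma^*\alpha$ is a class on $N_3$ with the same germ at $x$ as $\alpha$.
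\end{proof}

The proper map $N_1\to Q_1$ has a Leray spectral sequence with compact supports \cite[Chapter IV]{Br},
\[ H^p_c(Q_1;R^q\pi_*\Bbbk)\Longrightarrow H^{p+q}_c(N_1). \]
Since $Q_1\cong\R^{kn}$ and the coefficient sheaves are constant, only the column $p=kn$ can be nonzero. Therefore
\begin{equation}\label{shift}
H^{kn+q}_c(N_1)\cong A^q.
\end{equation}
Now $A^0\neq0$, because $N_1$ is nonempty. The compactly supported cohomology of a $d$-manifold vanishes above degree $d$. Hence $kn\leq d$, which is part d).

Finally, if the action is faithful then $K_M$ moves some point, so $k\geq1$ and $d\geq n$. \qed

\section{Application: dense subgroups}\label{appl}

To apply Theorem \ref{main}, we need to see that a single element with a fixed open set produces elements supported in every ball.

\begin{lemma}\label{local}
A group $\Gamma$ as in Theorem \ref{dense} is locally approximating.
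\end{lemma}

\begin{proof}
We first show that if $W$ is open and connected and $\Gamma_W\neq1$, then the closure $G$ of $\Gamma_W$ contains $D(W)$. Let $\phi\in D(W)$, and choose $\gamma_j\in\Gamma$ tending to $\phi$. For $g\in\Gamma_W$ we have $\gamma_jg\gamma_j^{-1}\in\Gamma_W$ for large $j$, so $\phi g\phi^{-1}\in G$. Thus $D(W)$ normalizes $G$. A nontrivial $g\in\Gamma_W$ displaces some ball $V\subset W$, so $G$ contains $[D(V),D(V)]$ by \eqref{double}. As $D(W)$ is simple, $G\supset D(W)$.

It therefore suffices to show that $\Gamma_B\neq1$ for every ball $B$. Let $C$ be the closure of any ball. Some element of $\Gamma$ maps $C$ into the open set fixed by the given nontrivial element. Conjugating, we get $\Gamma_{M\setminus C}\neq1$. Since $M\setminus C$ is connected, the closure of $\Gamma_{M\setminus C}$ contains $D(M\setminus C)$.

Choose a ball $V$ with closure in $B$. Cover $M\setminus B$ by the interiors of closed balls $C_1,\dots,C_l$ disjoint from the closure of $V$. Let
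\[ w(t_1,\dots,t_l)=[\,\cdots[[t_1,t_2],t_3],\dots,t_l]. \]
This word becomes trivial when any one variable is set equal to $1$. Since $D(V)$ has trivial center, there are $\phi_i\in D(V)$ with $w(\phi_1,\dots,\phi_l)\neq1$. Choose $g_i\in\Gamma_{M\setminus C_i}$ very close to $\phi_i$, and let $g=w(g_1,\dots,g_l)$. Then $g\neq1$.

There is $\eta>0$, independent of the $g_i$, such that each point $x$ in a neighborhood of $M\setminus B$ has its $\eta$-neighborhood inside some $C_j$. All the maps $g_i^{\pm1}$ move points of $C_j$ very little. So when we evaluate the word $g$ at $x$, every intermediate point stays in $C_j$, where $g_j$ is the identity. Hence $gx=x$, and $g\in\Gamma_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
By Lemma \ref{local}, Theorem \ref{main} applies. As $M$ is compact, $\{y:\Sigma(y)\neq\emptyset\}$ is open and closed. It is nonempty because the action is faithful, so it is all of $N$. Theorem \ref{main} c) now says that $\Sigma$ is continuous for the Hausdorff topology. This proves a).

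If $d<2n$, each $\Sigma(y)$ is a single point $\pi(y)$. The image of $\pi$ is closed and invariant, so $\pi$ is surjective. We may therefore run Section \ref{mainpf} with $k=1$ near any point of $M$, and Proposition \ref{constant} gives b).

Suppose that $d=n$. Then \eqref{shift} gives $A^q=0$ for $q>0$. Since $\pi$ is proper, the stalks of $R^q\pi_*\Bbbk$ are the \v{C}ech cohomology groups of the fibers. So each fiber has finitely many components, and each component is acyclic. As $R^0\pi_*\Bbbk$ is constant over $Q_1$, restriction from $H^0(N_1)$ to $H^0(\pi^{-1}x)$ is an isomorphism for all $x\in Q_1$. In other words, each component of $N_1$ contains exactly one component of each of these fibers. Thus the space $M'$ of components of fibers of $\pi$ is a finite cover of $M$. The action of $\Gamma$ on $N$ descends to $M'$ and covers the action on $M$.

The map $N\to M'$ has acyclic fibers. By the Leray spectral sequence it is an isomorphism on cohomology over every field. Both spaces are compact manifolds, so it is an isomorphism on integral homology.
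\end{proof}

\begin{proof}[Proof of Corollary \ref{volume}]
Let $\lambda$ be an invariant probability measure on $N$ with full support. Then
\[ A\longmapsto\int|\Sigma(y)\cap A|\,d\lambda(y) \]
is a finite $\Gamma$-invariant Borel measure on $M$. A compact subset of a ball has arbitrarily many disjoint translates under $\Gamma$, so this measure is zero. Hence the open set $\{y:\Sigma(y)\neq\emptyset\}$ is null, and therefore empty. So $K_M$ acts trivially. The standard action of $F$ on $M=(0,1)$ is locally approximating, with $K_M=F'$, and the second statement follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{extension}]
Suppose the action extends to $N$, where $\partial N=M$. We may take $N$ connected. The action is faithful, and $d=n+1<2n$, so Theorem \ref{dense} gives a continuous map $\pi\colon N\to M$. A point $x\in\partial N$ is moved by $K_B$ for every ball $B\subset M$ containing it. Thus $\pi(x)=x$, and $\pi$ is a retraction of $N$ onto its boundary. This is impossible, since the mod $2$ fundamental class of $\partial N$ vanishes in $N$.
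\end{proof}

\section{Smoothness, compactness, and semiconjugacy}\label{remarks}

We end with examples showing what the hypotheses are for, and with two questions.

\boldhead{Smoothness}
Theorems \ref{main} and \ref{product} are false for bi-Lipschitz actions. By Thurston's stability theorem \cite{Th2}, the group $D(\R^n)$ is locally indicable, hence left-orderable. So each of its countable subgroups acts faithfully on the circle by orientation-preserving homeomorphisms. Every such action of a countable group is conjugate to a bi-Lipschitz one \cite[Th\'eor\`eme D]{DKN}. For every $n$, then, there are countable locally approximating subgroups of $D(\R^n)$ with faithful bi-Lipschitz actions on the circle. By Theorem \ref{main}, they have no faithful $C^1$ action on a compact manifold of dimension less than $n$. Likewise $(F')^m$ is left-orderable, so it has a bi-Lipschitz action on the circle with a free orbit.

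These examples have $M$ noncompact, and our methods do not address the following question.

\begin{question}
For $M$ closed of dimension at least $3$, which finitely generated groups as in Theorem \ref{dense} act faithfully by homeomorphisms on a compact manifold of smaller dimension?
\end{question}

\boldhead{Compactness and supports}
Some compactness is needed in the target, since every countable group is the deck group of a covering of open surfaces. The element with a fixed open set in Theorem \ref{dense} is needed too. A generic sequence in $\Diff^\infty(M)_0$ generates a dense free group, and countable free groups embed in $\mathrm{PSL}_2(\R)$.

\boldhead{Semiconjugacy}
The map $N\to M'$ in Theorem \ref{dense} c) need not be injective. Ghys and Sergiescu \cite{GS} construct smooth actions of $T$ on the circle with an invariant minimal Cantor set, and for these the map collapses the gaps. We have shown that the fibers are acyclic, but we have not shown that they are cell-like, and so we leave open the following.

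\begin{question}
In Theorem \ref{dense} c), must $N$ be homeomorphic to $M'$?
\end{question}

\end{document}
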